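\documentclass{llncs}
\usepackage{amssymb}
\usepackage{amsmath}

\begin{document}

\title{Tangled Thrackles: A Near-Linear Bound on Touchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Suppose that any two of $n$ arcs in the plane meet exactly once, as the edges of a thrackle do, but that they may touch instead of crossing, and that no three arcs share a point. Pach conjectured that only $O(n)$ pairs can touch; the best bound was $O(n^{3/2})$. We prove the bound $O(n^{1+\varepsilon})$ for every $\varepsilon>0$. More generally, $n$ pseudo-segments whose disjointness graph contains no $K_{t,t}$ have $O(n^{1+\varepsilon})$ disjoint pairs. For arcs that pairwise meet {\em at most} once, we show that the maximum number of touchings is $\Theta(n^{4/3})$. Here the best upper bound was $O(n^{5/3})$.
\end{abstract}

\section{Introduction}

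A {\em thrackle} is a drawing of a graph in which any two edges have exactly one point in common, an end vertex or a crossing. Conway conjectured that this condition is so rigid that the edges never outnumber the vertices. Lov\'asz, Pach, and Szegedy~\cite{LPS} proved a linear bound. Its constant was lowered in a series of papers, to $1.3984$ by Fulek and Pach~\cite{FP}, and recently to $4/3$ by Simon~\cite{Si} and to $5/4$ by Filkovi\'c~\cite{Fi}.

We do not settle Conway's conjecture. Our subject is another conjecture about the rigidity of the same condition. In a {\em tangled thrackle}~\cite{PRT}, the unique common point of two edges may also be a touching, and no three edges share an interior point. Ruiz-Vargas, Suk, and T\'oth~\cite{RST} showed that a tangled thrackle on $n$ vertices has $O(n)$ edges. How many pairs of them can touch? Pach conjectured (see~\cite{AK24}) that $n$ arcs, any two meeting exactly once and no three sharing a point, have $O(n)$ touchings. This was proved by Gy\"orgyi, Hujter, and Kisfaludi-Bak~\cite{GHK} when all endpoints lie in a bounded number of cells, and by Ackerman and Keszegh~\cite{AK24} for $x$-monotone arcs. In general, the bound $O(n^{7/4})$ of Keszegh and P\'alv\"olgyi~\cite{KP} was improved to $O(n^{3/2})$ by Ackerman and Keszegh~\cite{AK26}. We show that the conjectured exponent is the correct one.

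\begin{theorem}\label{thm:once}
Let $\varepsilon>0$. If any two of $n$ arcs in the plane have exactly one point in common, and no three share a point, then $O_\varepsilon(n^{1+\varepsilon})$ pairs touch. The same bound holds for the edges of a tangled thrackle on $n$ vertices.
\end{theorem}

We deduce this from a statement that does not mention touchings. {\em Pseudo-segments} are arcs any two of which are disjoint or meet in a single crossing. Their {\em disjointness graph} has the arcs as vertices and the disjoint pairs as edges.

\begin{theorem}\label{thm:disjoint}
Let $t\ge2$ and $\varepsilon>0$. If the disjointness graph of $n$ pseudo-segments contains no $K_{t,t}$, then it has $O_{t,\varepsilon}(n^{1+\varepsilon})$ edges.
\end{theorem}

The variant in which two arcs meet {\em at most} once goes back to Pach and Sharir~\cite{PS}. Point--line incidences give examples with $\Omega(n^{4/3})$ touchings. The best upper bounds were $O(n^{5/3})$ in general and $O(n^{4/3}\log^{1/3}n)$ for $x$-monotone arcs~\cite{AK26}. We close both gaps.

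\begin{theorem}\label{thm:atmost}
Suppose that any two of $n$ arcs in the plane have at most one point in common, no three share a point, and $X$ pairs cross. Then $O(n+n^{2/3}X^{1/3})$ pairs touch. In particular, there are $O(n^{4/3})$ touchings, and this bound is tight.
\end{theorem}

The heart of the proof of Theorem~\ref{thm:disjoint} is Proposition~\ref{prop:mixed}. It is a Jordan curve argument that restricts where two arcs can cross, and it lets us treat the possible locations of a crossing one at a time. The other ingredients adapt known methods: reduction to arcs with both ends on a closed curve, as in Fox, Pach, and Suk~\cite{FPS}; dyadic splitting of comparisons, as in~\cite{BCSTT}; and random sampling in the style of Clarkson and Shor~\cite{CS}. For related $K_{t,t}$-free incidence bounds, see Chan and Har-Peled~\cite{CH}. We also use divisions of planar graphs, which are applied to incidence geometry in~\cite{Div}.

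\section{Terminology}

We regard the plane as part of the sphere, and we may assume that all arcs are polygonal. A {\em family} is a finite set of simple arcs such that any two have at most one common point, no three have a common point, and no endpoint lies on another arc. The last condition can be achieved by prolonging the arcs slightly. For pseudo-segments, the second can be achieved by a perturbation. Each common point is a {\em crossing} or a {\em touching}. A touching can be {\em pulled apart}; we may then record it by a short segment, its {\em spur}, joining the two arcs.

A {\em cell} of a family is a component of the complement of its union. Each endpoint is on the boundary of exactly one cell, and we say that it lies in that cell.

A {\em chord} of a closed topological disc is an arc in the disc that meets the boundary precisely in its endpoints. It divides the disc into two closed {\em caps}. The {\em base} of a cap is its intersection with the boundary of the disc. Two chords in a family cross if and only if their endpoints alternate.

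A {\em block} is a product $A\times B$ of two subfamilies with no common member. The arcs in $A$ are its {\em rows}, those in $B$ are its {\em columns}, and its {\em weight} is $|A|+|B|$. Logarithms are binary.

\section{Proof of Theorems~\ref{thm:once} and~\ref{thm:disjoint}}

We use the existence of divisions with few holes; see Klein, Mozes, and Sommer~\cite{KMS}.

\begin{lemma}[\cite{KMS}]\label{lem:kms}
For every $k\ge1$, a plane triangulation with $v$ vertices is the union of $O(1+v/k^2)$ subgraphs, called regions, with the following properties. Each region has $O(k^2)$ vertices. Only $O(k)$ of them, its boundary vertices, belong to other regions as well, and these lie on $O(1)$ faces of the region.
\end{lemma}

To apply it to a simple plane graph, we first add edges to get a triangulation. The next two lemmas are routine. Their proofs are in Section~\ref{sec:deferred}.

\begin{lemma}\label{lem:caps}
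Let $A$ be a nonempty family of chords of a disc, without touchings, and choose a cap $K(a)$ of each $a\in A$. Let $B$ be a finite set of points of the disc, none on a chord, and let $Z=\{(a,b):b\in K(a)\}$. If $M\subseteq Z$ contains no $K_{t,t}$, then
$$|M|=O_t\bigl(|B|+|A|^{1/t}|Z|^{1-1/t}\log(2|A|)\bigr).$$
\end{lemma}

\begin{lemma}\label{lem:hit}
Let $n\ge2$ and $d\ge1$ be integers. In a graph of maximum degree at most $d$, consider at most $n$ vertex sets, each of size at least $\Delta=6d\lceil2\log n\rceil$. Then some independent set meets all of them.
\end{lemma}

\begin{lemma}\label{lem:compare}
Let $A\times B$ be a block of weight $w\le n$, and let $f\colon A\cup B\to\mathbb R$. The block can be partitioned into blocks of total weight $O(w\log n)$, in each of which $f(a)<f(b)$ for all pairs $(a,b)$, or $f(a)>f(b)$ for all pairs, or $f$ is constant.
\end{lemma}

\begin{proof}
Replace the values of $f$ by their ranks, written as binary words of equal length. For each word $u$, form one block from the rows with prefix $u0$ and the columns with prefix $u1$, and another with $0$ and $1$ exchanged. Add one block for each value of $f$.\qed
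\end{proof}

We come to the main lemma. If a closed curve cuts an arc into pieces, the first and the last are called its {\em end pieces}.

\begin{lemma}\label{lem:main}
Consider a family of $n$ pseudo-segments whose disjointness graph contains no $K_{t,t}$ and has maximum degree at most $d$, where $d\ge1$. Let $A\times B$ be a block. Let $\Gamma$ be a simple closed curve, in general position with respect to the arcs, that crosses each row and column at least twice and at most $m$ times, and has all their endpoints on the same side. Suppose that no end piece of a row crosses an end piece of a column. Then $A\times B$ contains
$$O_{t,m}\bigl(d^{1-1/t}\,n\,(\log n)^{O_m(1)}\bigr)$$
disjoint pairs.
\end{lemma}

\begin{proof}
We refine the block in $O_m(1)$ rounds. Each round partitions every current block and multiplies the total weight by $O_m(\log n)$. It suffices to show that each final block of weight $w$ contains $O_t(d^{1-1/t}w\log^2n)$ disjoint pairs.

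Orient the arcs, and order the points of $\Gamma$ linearly by cutting it at a point. An arc $a$ crosses $\Gamma$ successively at $x_1(a),\dots,x_p(a)$, and these points cut it into pieces $a^0,\dots,a^p$. The end pieces lie in one of the two discs bounded by $\Gamma$, which we call $\mathbb D$. Each end piece runs from its {\em root} on $\Gamma$ to its {\em tip}. All other pieces are chords of one of the two discs.

Classify the rows, and also the columns, by the number and the relative order of their points $x_i$. Then, for each $i$ and $j$, apply Lemma~\ref{lem:compare} with $f=x_i$ on the rows and $f=x_j$ on the columns. In every resulting block the following holds.
\begin{itemize}
\item[(H)] All rows cross $\Gamma$ the same number $p$ of times, and all columns the same number $q$ of times. The relative order of the $p+q$ points $x_i(a),x_j(b)$ is the same for all pairs $(a,b)$.
\end{itemize}
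If a chord of a row crosses a chord of a column, then by (H) all pairs in the block cross, and we discard it. In the remaining blocks, every crossing of a row and a column involves one chord and one end piece.

The {\em place} $(i,j)$ is the set of pairs $(a,b)$ in the block for which $a^i$ crosses $b^j$. It is {\em active} if it is nonempty. An active place is a {\em row place} if $a^i$ is the chord, and a {\em column place} otherwise. Distinct places are disjoint sets, because two arcs cross at most once. Everything we say about row places also holds with rows and columns exchanged.

Let $P=(i,j)$ be a row place. By (H), for each row $a$, the roots of all pieces $b^j$ lie on the same side of the chord $a^i$ of $\mathbb D$. Let $K_P(a)$ be the cap on the other side. Then
\begin{equation}\label{eq:cap}
(a,b)\in P\quad\Longleftrightarrow\quad\text{the tip of $b^j$ lies in $K_P(a)$.}
\end{equation}
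Next we refine so that the following holds for every active place.
\begin{itemize}
\item[(N)] If the chords of two caps $K_P(a)$ and $K_P(a')$ do not cross, then one cap contains the other.
\end{itemize}
Cut $\Gamma$ at the root of some $b^j$, so that the bases of these caps become intervals, and number their endpoints consecutively. Let $f(a)$ be the number in the base of $K_P(a)$ that is divisible by the highest power of $2$. Split the rows into $O(\log n)$ classes according to this power. Within a class, bases with different values of $f$ are disjoint, since they are separated by a multiple of a higher power. Their caps are then disjoint too. For a column $b$, let $f(b)$ be the common value of $f(a)$ over the rows of the class with $(a,b)\in P$, or $0$ if there is no such row. Apply Lemma~\ref{lem:compare}. The place $P$ remains active only in blocks where $f$ is constant. There all bases share a point, which gives (N). Both (H) and (N) are inherited by subblocks.

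\medskip
Our aim is to reduce the number of active places. For two active places $P$ and $Q$, let $G(P,Q)$ be the directed graph with an edge $a\to b$ for each $(a,b)\in P$, and an edge $b\to a$ for each $(a,b)\in Q$. If it is acyclic, apply Lemma~\ref{lem:compare} to a topological ordering. In each resulting block, $P$ or $Q$ is inactive. We call this {\em separating} $P$ from $Q$.

If $G(P,Q)$ has a directed cycle, then a shortest directed cycle on a subset of its vertices is induced. An induced cycle has $k\ge2$ rows and $k$ columns, on which $P$ and $Q$ are disjoint perfect matchings. Suppose that $P=(i,j)$ is a row place. By~(\ref{eq:cap}), none of the $k$ caps $K_P(a)$ contains another. By (N), their chords cross pairwise. We may therefore draw $\mathbb D$ as a rectangle in which these chords form a wiring diagram~\cite{Go}: they are $x$-monotone, they join the left side to the right side, and $K_P(a)$ lies below $a^i$. By (H), they are all oriented in the same direction.

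Number the rows $a_1,\dots,a_k$ from top to bottom on the left side. Let $z_l$ be the crossing of $a_l$ with its partner in $P$. The partner's end piece starts above all $k$ chords and crosses only $a_l^i$. Hence $z_l$ lies on the upper envelope, and so:
\begin{itemize}
\item[(W)] For $l<l'$, the crossing of $a_l$ and $a_{l'}$ lies on their chords, to the right of $z_l$ and to the left of $z_{l'}$.
\end{itemize}

\begin{proposition}\label{prop:same}
If $P=(i,j)$ and $Q=(i',j')$ are row places with $i\ne i'$, then $G(P,Q)$ is acyclic.
\end{proposition}

\begin{proof}
In an induced cycle, $a_1^i$ would cross $a_2^i$, and $a_1^{i'}$ would cross $a_2^{i'}$.\qed
\end{proof}

Separate all such pairs, and do the same for column places. Now all row places of a block have the same first index, and all column places have the same second index.

\begin{proposition}\label{prop:mixed}
In such a block, if $P$ is a row place and $Q$ is a column place, then $G(P,Q)$ is acyclic.
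\end{proposition}

\begin{proof}
Reversing all rows or all columns if necessary, we may assume that $P=(i,0)$ and $Q=(0,j)$. Consider an induced cycle. Each of its arcs has one $P$-crossing and one $Q$-crossing within the cycle. For a row $a$, let $a^*$ be its subarc directed from the $P$-crossing to the $Q$-crossing. For a column $b$, let $b^*$ be its subarc directed from the $Q$-crossing to the $P$-crossing. These $2k$ subarcs form a directed closed curve $C$. Reflecting the wiring diagram of $P$ if necessary, assume that each $a_l^*$ leaves $z_l$ to the right.

We claim that $C$ is simple. For $l<l'$, (W) shows that the only common point of $a_l$ and $a_{l'}$ is not on $a_{l'}^*$. So the arcs $a^*$ are pairwise disjoint. The same argument, applied to the wiring diagram of $Q$, shows that the arcs $b^*$ are pairwise disjoint. Finally, $a^*\subseteq a^0\cup\dots\cup a^i$ and $b^*\subseteq b^0\cup\dots\cup b^j$. The only active places with indices in these ranges are $P$ and $Q$, and their crossings are the points at which consecutive subarcs of $C$ are joined. This proves the claim.

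Walk from $z_k$ to the left along $a_k^i$. The curve $C$ arrives at $z_k$ from above and leaves to the right, so the walk starts on the right-hand side of $C$. After leaving $z_k$, the walk meets no arc $b^*$. By (W), it meets every $a_l^*$ with $l<k$, and it reaches each of them from above. Since $a_l^*$ is directed to the right there, the walk first returns to $C$ on its left-hand side. This contradicts the Jordan curve theorem.\qed
\end{proof}

Separate all these pairs as well. Up to exchanging rows and columns, the only places that can still be active in a block are $P=(i,0)$ and $Q=(i,q)$, for a single index $i$.

\begin{proposition}\label{prop:ends}
If both are active, then $G(P,Q)$ has no directed cycle whose columns cross pairwise.
\end{proposition}

\begin{proof}
If there is such a cycle, then there is an induced one. Use the wiring diagram of $P$. For a column $b$ of the cycle, let $a_{\pi(b)}$ and $a_{\sigma(b)}$ be its partners in $P$ and $Q$. The maps $\pi$ and $\sigma$ are bijections onto $\{1,\dots,k\}$, and $\pi(b)\ne\sigma(b)$ for all $b$. By (H), there are two cases.

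Suppose that the roots of the pieces $b^q$ lie above all chords. Up to their crossings with the chords, $b^0$ and $b^q$ are disjoint arcs in $\mathbb D$ from the top boundary to the upper envelope. They reach the envelope in the order of their roots, and by (H) this order is the same for all $b$. Hence $\pi(b)-\sigma(b)$ has the same sign for all $b$, which is impossible for two bijections.

Suppose that the roots of the pieces $b^q$ lie below all chords. Cut each column $b$ at its $P$-crossing and its $Q$-crossing into a middle part $b^*$ and two tails. Each point of $\mathbb D$ interior to $b^*$ lies in all $k$ caps $K_P(a_l)$ or in none. Indeed, this holds for the points $x_j(b)$ by (H), and the interior of $b^*$ meets none of the $k$ chords. One tail of $b$ lies only in the cap with index $\pi(b)$. The other lies in all caps except the one with index $\sigma(b)$. If $k=2$, both tails thus lie only in the cap with index $\pi(b)$. For every $k\ge2$, it follows that the tails of a column meet no other column of the cycle.

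So any two arcs $b^*$ cross exactly once. They avoid the closed region between the upper and the lower envelope, except at their ends. The complement of this region in the sphere is an open disc, and therefore the ends of any two of them alternate along its boundary. Along the upper envelope from left to right, the chords appear in the order $1,\dots,k$. They appear in the same order along the lower envelope from right to left. Alternation now says that $\pi(b)<\pi(b')$ implies $\sigma(b)<\sigma(b')$. Hence $\pi=\sigma$, a contradiction.\qed
\end{proof}

It remains to count. In a block of weight $w$ with no active place, all pairs are disjoint. It has fewer than $t$ rows or fewer than $t$ columns, and so at most $tw$ pairs.

Let $\Delta$ be as in Lemma~\ref{lem:hit}. Call a block {\em good} if, for one of the places $P,Q$ that we are considering, each row is in at most $d+\Delta$ pairs outside that place. By~(\ref{eq:cap}), the pairs outside a place are the incidences between the tips and the complementary caps. They include all disjoint pairs. By Lemma~\ref{lem:caps}, a good block of weight $w$ has $O_t(d^{1-1/t}w\log^2n)$ disjoint pairs. A block with just one active place is good.

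Finally, let both $P$ and $Q$ be active. Every subblock has a row in fewer than $\Delta$ pairs of $P$, or a column in no pair of $Q$. Otherwise, Lemma~\ref{lem:hit}, applied to the disjointness graph, gives a set $I$ of pairwise crossing columns of the subblock that contains a $P$-partner of each of its rows. On these rows and $I$, every vertex of $G(P,Q)$ has an outgoing edge. This yields a cycle, contrary to Proposition~\ref{prop:ends}.

Delete such rows and columns one at a time until nothing is left, let $f$ be the time of deletion, and apply Lemma~\ref{lem:compare}. Where $f(a)>f(b)$, there is no pair of $Q$. Where $f(a)<f(b)$, each row is in fewer than $\Delta$ pairs of $P$. So all resulting blocks are good, and Lemma~\ref{lem:main} follows.\qed
\end{proof}

Crossings between end pieces are handled by recursion.

\begin{lemma}\label{lem:degree}
If the disjointness graph of $n$ pseudo-segments contains no $K_{t,t}$ and has maximum degree at most $d$, where $d\ge1$, then it has $O_{t,\varepsilon}(d^{1-1/t}n^{1+\varepsilon})$ edges.
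\end{lemma}

\begin{proof}
Let $g(n)$ be the maximum number of edges for at most $n$ arcs. Let $r\ge t$ be a constant to be chosen, and assume that $n$ is large in terms of $r$.

Choose $r$ arcs uniformly at random. There are $O_t(n^{2-1/t})$ disjoint pairs by the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST}, so the chosen arcs cross pairwise with probability at least $3/4$. Walk along an arc from an endpoint until a chosen arc is met or the arc ends. The expected number of crossings passed is at most $\sum_{s\ge1}(1-r/n)^s\le n/r$. We can therefore fix $r$ pairwise crossing arcs for which the $2n$ walks pass at most $4n^2/r$ crossings in total. Remove the chosen arcs and the fewer than $t$ arcs disjoint from all of them. This loses at most $(r+t)n$ disjoint pairs.

The union of the chosen arcs is connected. Delete short stretches without crossings to turn it into a tree, and let $\Gamma$ bound a thin neighborhood of this tree. Every remaining arc crosses $\Gamma$ between $2$ and $2r$ times, and its endpoints lie outside the neighborhood.

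Put $k=\lceil n/r\rceil$. Form a plane graph from the end pieces, with vertices at their ends and crossings and $k$ further vertices on each end piece. It has $O(n^2/r)$ vertices. Lemma~\ref{lem:kms} gives $O(r)$ regions. The {\em cluster} of a region consists of the arcs having an end piece with a vertex in it. Such an end piece contains a boundary vertex of the region, or has all of its vertices, at least $k$ in number, in the region. Each vertex is on at most two end pieces. Hence, for an absolute constant $c\ge1$, there are at most $cr$ clusters, each of at most $cn/r$ arcs. Every arc is in a cluster, and two arcs whose end pieces cross share a cluster.

Classify the arcs by the set of clusters containing them. There are at most $2^{cr}$ classes. Two classes with no common cluster form a block to which Lemma~\ref{lem:main} applies. All other pairs lie within clusters. Thus,
$$g(n)\le cr\,g(\lfloor cn/r\rfloor)+O_{t,r}\bigl(d^{1-1/t}\,n\,(\log n)^{O_r(1)}\bigr).$$
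Choose $r$ so that $cr(c/r)^{1+\varepsilon}\le1/2$. The lemma follows by induction on $n$.\qed
\end{proof}

\noindent{\it Proof of Theorem~\ref{thm:disjoint}. }
Pass to a subfamily, with $n$ arcs and $e$ disjoint pairs, that maximizes $\rho=e/n^{1+\varepsilon}$. We have to bound $\rho$. Fix an integer $L$ with $4^{1+\varepsilon}L^{-\varepsilon}\le1/2$. We may assume that $e\ge n\ge L$.

The set $U$ of arcs of degree greater than $Le/n$ has size less than $2n/L$. Split the other arcs into $L$ parts of size at most $2n/L$. Applying maximality to the union of $U$ with each part, we see that at most $L\rho(4n/L)^{1+\varepsilon}\le e/2$ disjoint pairs involve $U$. Remove $U$ and apply Lemma~\ref{lem:degree} with $\varepsilon/t$ in place of $\varepsilon$. This gives
$$e/2=O_{t,\varepsilon}\bigl((e/n)^{1-1/t}n^{1+\varepsilon/t}\bigr),$$
that is, $e/n=O_{t,\varepsilon}(n^{\varepsilon})$.\qed

\medskip
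\noindent{\it Proof of Theorem~\ref{thm:once}. }
Pull all touchings apart. We obtain pseudo-segments whose disjoint pairs are exactly the pairs that touched. A copy of $K_{t,t}$ would give $t^2$ touchings among $2t$ of the original arcs. For a large absolute constant $t$, this is excluded by~\cite{AK26}, and also by Theorem~\ref{thm:atmost}, which is proved independently below. So Theorem~\ref{thm:disjoint} applies.

A tangled thrackle on $n$ vertices has $O(n)$ edges~\cite{RST}. Redraw the ends of the edges in a small disc around each vertex so that any two of them cross once there. Then apply the first statement.\qed

\begin{remark}
Theorem~\ref{thm:once} fails in the projective plane. Take $n$ points and $n$ lines with $\Omega(n^{4/3})$ incidences. Through each point draw a new generic line, and delete a short piece of it around the point. Perturb the old lines through the point so that all of them bound the cell containing one of the two new ends. Prolong that end until it has touched each of them. Finally, open each old line at a generic point. Any two of the $2n$ arcs meet exactly once, and $\Omega(n^{4/3})$ pairs touch.
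\end{remark}

\section{Proof of Theorem~\ref{thm:atmost}}

Let $R$ and $B$ be subfamilies with no common member. We say that $B$ is {\em on one side} of $a\in R$ if $a$ can be completed to a simple closed curve, by an arc meeting no other member of $R\cup B$, so that all of $B$ lies in one of the two closed regions it bounds.

\begin{lemma}\label{lem:sides}
If $B$ is on one side of each arc of $R$, and $R$ is on one side of each arc of $B$, then there are at most $3(|R|+|B|)$ touchings between $R$ and $B$.
\end{lemma}

\begin{proof}
Shorten each arc so that it extends just beyond its first and last touching with the other class, and drop it if there is none. Arcs of different classes do not cross. If $a\in R$ crossed a shortened arc of $R$, then two touchings on the latter would be separated by the closed curve through $a$, although both lie on arcs of $B$. The same holds for $B$, so no crossings remain. Pull the touchings apart, insert spurs, and contract each arc to a point. The spurs form a simple planar graph.\qed
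\end{proof}

\begin{lemma}\label{lem:anchored}
Let $A$ be a family whose endpoints lie in at most $h$ cells, and let $R\subseteq A$. Then $O_h(|A|+|R|^{10/9})$ touchings involve an arc of $R$.
\end{lemma}

\begin{proof}
First let $h=1$. Join all endpoints by a tree in their cell, and remove a thin neighborhood of the tree. The arcs become chords of a disc. If two chords touch, then a cap of one and a cap of the other have disjoint bases.

Identify the boundary with $\mathbb R/\mathbb Z$. For each cap of a chord of $A$, lift the complement of its base to an open interval $J\subseteq(0,2)$. For each cap of a chord of $R$, take the two lifts $I$ of its base that start in $[0,2)$. The two bases are disjoint exactly when $I\subseteq J$ for one of these lifts. List the $4|R|$ intervals $I$ by decreasing left end, and again by increasing right end. Those contained in $J$ form the intersection of a prefix of the first list and a prefix of the second.

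Let $q=\lceil(4|R|+1)^{1/18}\rceil$. A {\em standard set} of a list consists of the entries in positions $uq^{s+1}+1,\dots,uq^{s+1}+cq^s$, for integers $u\ge0$, $0\le s<18$, and $0<c<q$. By expansion in base $q$, every prefix is a union of at most $18$ standard sets. Every entry lies in at most $18q$ standard sets.

Take one standard set from each list. Let $R'$ consist of the chords with an interval $I$ in both sets. Let $B'$ consist of the chords with an interval $J$ whose prefixes use both sets. All these intervals $I$ lie in all these intervals $J$. If $R'$ and $B'$ are nonempty, the corresponding bases thus lie in two complementary arcs of the boundary. Completing the chords outside the disc, we see that Lemma~\ref{lem:sides} applies. Every touching to be counted occurs in some such pair $R',B'$, and
$$\sum(|R'|+|B'|)\le4|R|(18q)^2+2|A|\cdot18^2=O(|A|+|R|^{10/9}).$$

We proceed by induction on $h$. Suppose that an arc has its endpoints in different cells. Delete it, and cut small gaps in the arcs that crossed it. At most $|A|$ touchings are lost, the sizes of $A$ and $R$ at most double, and all endpoints now lie in at most $h-1$ cells. If there is no such arc, classify the arcs by the cell containing their endpoints. Within a class, use the case $h=1$. Between two classes, use Lemma~\ref{lem:sides}, completing each arc inside its cell. An arc of the other class starts and ends in the other cell and meets this closed curve at most once, so it stays on the side containing that cell.\qed
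\end{proof}

\begin{lemma}\label{lem:loose}
Let a family be partitioned into $A$ and $S$. If the endpoints of the arcs of $A$ lie in at most $h$ cells of the whole family, then $O_h(|A|+|S|^2)$ touchings involve an arc of $S$.
\end{lemma}

\begin{proof}
Let $s,s'\in S$ be disjoint. An arc of $A$ touching both consists of an initial part ending at $s$, a middle part from $s$ to $s'$, and a final part. Classify these arcs by the cells of their initial and final endpoints.

Take three arcs of one class, and pull the touchings apart, inserting spurs. Contract $s$, $s'$, and a tree joining the initial endpoints inside their cell to three points. Put a vertex on each of the three arcs at its spur to $s$. The spurs, the initial parts, and the middle parts form a drawing of $K_{3,3}$. By the Hanani--Tutte theorem~\cite{Tu}, two independent edges cross. So the initial part of one arc crosses the middle part of another; call such a pair of arcs red. By symmetry, the final part of one of the three arcs crosses the middle part of another. This pair is not red, since it crosses only once. Every triple thus contains a red pair and a pair that is not red. As the Ramsey number $R(3,3)$ is $6$, a class has at most five arcs.

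If $s$ and $s'$ meet, cut a gap in $s$ there and treat its two parts separately. Hence any two arcs of $S$ are both touched by at most $10h^2$ arcs of $A$. Since $x\le1+\binom x2$ for integers $x\ge0$, the number of touchings involving $S$ is at most $|A|+(10h^2+1)\binom{|S|}2$.\qed
\end{proof}

The next lemma cuts a family into groups to which these bounds apply, while cutting certain prescribed arcs less often.

\begin{lemma}\label{lem:cut}
Consider a family of at most $3n$ arcs, some of them called heavy. Let it have $N$ common points, of which $N'$ lie on heavy arcs. Let $\lambda,k$ be positive integers with $\lambda,k\le D\le n$ and $N+\lambda^2N'=O(nD)$. Then we can select nonoverlapping subarcs, called pieces, and distribute them into $O(nD/k^2)$ groups so that the following hold.
\begin{itemize}
\item[(i)] All but $O(nD/k)$ common points are common points of two pieces in one group.
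\item[(ii)] Each group has $O(k^2/D)$ {\em loose} pieces, that is, pieces containing an original endpoint. It has $O(k)$ other pieces, whose endpoints lie in $O(1)$ cells of the group.
\item[(iii)] The heavy arcs yield $O(n+nD/(k\lambda))$ pieces in total.
\end{itemize}
\end{lemma}

\begin{proof}
Pull the touchings apart and insert spurs. On each heavy arc, take a middle stretch containing all its crossings and spurs, and replace it by $\lambda$ parallel strands with common ends. Number the strands, and prolong each spur across all strands of its arcs. Put $\lceil D\rceil$ extra vertices next to each endpoint of each arc. The result, subdivided where necessary, is a simple plane graph with $O(nD)$ vertices. Lemma~\ref{lem:kms} gives $O(nD/k^2)$ regions with $O(nD/k)$ boundary vertices in total.

Each vertex is interior to at most two strands. So for some $j$, the interiors of the $j$th strands contain $O(nD/(k\lambda))$ boundary vertices. Keep only these strands. With the touchings restored along the spurs, we have a copy of the original family.

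Call a common point lost if it is a crossing at a boundary vertex, or a touching whose spur contains a boundary vertex. There are $O(nD/k)$ lost points. Cut the arcs at all boundary vertices, and keep the pieces containing a common point that is not lost. This gives (iii). Each piece has an interior vertex and no boundary vertex in its interior, so it lies in a unique region. Group the pieces by region. This gives (i).

A loose piece contains $\lceil D\rceil$ extra vertices, so a group has $O(k^2/D)$ of them. Every other piece ends at two boundary vertices, and at most four pieces end at any vertex. Shorten the pieces slightly at the boundary vertices. Their new endpoints then lie in the cells containing the $O(1)$ faces given by Lemma~\ref{lem:kms}. This gives (ii).\qed
\end{proof}

\noindent{\it Proof of Theorem~\ref{thm:atmost}. }
Let $T$ be the number of touchings, and put $D=(X+T)/n\le n$. We show that $T=O(nD^{1/3})$. Since $T\le nD$, we may assume that $D$ is large.

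Apply Lemma~\ref{lem:cut} with no heavy arcs, $\lambda=1$, and $k=\lceil D^{3/4}\rceil$. There are $O(nD^{-1/2})$ groups, each of $O(D^{3/4})$ pieces, and $O(nD^{1/4})$ points are lost. By Lemma~\ref{lem:anchored}, the number of touchings within groups that involve no loose piece is
$$O\bigl(nD^{-1/2}(D^{3/4})^{10/9}\bigr)=O(nD^{1/3}).$$
There are at most $2n$ loose pieces, and each meets $O(D^{3/4})$ pieces of its group. So they contain $N'=O(nD^{3/4})$ common points, the lost ones included.

Return to the original arcs, cut off just these loose pieces, and declare them heavy. The new family has at most $3n$ arcs, and it remains to count the touchings that involve a heavy arc. Apply Lemma~\ref{lem:cut} with $\lambda=\lceil D^{1/8}\rceil$ and $k=\lceil D^{2/3}\rceil$. This time there are $O(nD^{-1/3})$ groups, and $O(nD^{1/3})$ points are lost.

A group has $O(D^{1/3})$ loose pieces, which take part in $O(D^{2/3})$ touchings by Lemma~\ref{lem:loose}. Let $R$ be the set of its other pieces that come from heavy arcs. As $|R|=O(D^{2/3})$, Lemma~\ref{lem:anchored} shows that they take part in $O(D^{2/3}+|R|D^{2/27})$ further touchings. Summing over the groups and using (iii), we get
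$$O\bigl(nD^{1/3}+(n+nD^{1/3-1/8})D^{2/27}\bigr)=O(nD^{1/3}).$$

Thus $T=O(n^{2/3}(X+T)^{1/3})$. This gives $T=O(n)$ if $T\ge X$, and $T=O(n^{2/3}X^{1/3})$ otherwise.

The matching lower bound is known; see~\cite{AK24}. Take $n$ points and $n$ lines with $\Omega(n^{4/3})$ incidences. Near each point, perturb the incident lines so that all appear on their upper envelope, and add a short arc touching each of them from above.\qed

\section{Deferred proofs}\label{sec:deferred}

\noindent{\it Proof of Lemma~\ref{lem:caps}. }
Put $m=|A|$. The {\em depth} of a point is the number of chosen caps containing it, not counting those whose chords pass through it. On any chord, the points of depth $0$ form an intersection of subarcs, hence a subarc. A crossing of depth $0$ is an end of this subarc. So there are at most $m$ crossings of depth $0$.

Keep each cap independently with probability $1/2$. A crossing of depth at most $t$ survives and gets depth $0$ with probability at least $2^{-t-2}$. Hence there are $O_t(m)$ such crossings. Every cell of depth $t$ in the disc has one of them, or an endpoint of a chord, as a corner. So there are $O_t(m)$ cells of depth $t$.

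For $k\ge2$, call a set of $t$ caps {\em $k$-shallow} if they share a point of $B$ of depth at most $k$. Keep each cap with probability $1/k$. With probability at least $k^{-t}(1-1/k)^k\ge k^{-t}/4$, these are exactly the surviving caps containing that point. The expected number of cells of depth $t$ is $O_t(m/k)$. Therefore there are $O_t(mk^{t-1})$ $k$-shallow sets.

Let $B_k$ be the set of points of $B$ with depth in $(k/2,k]$, so that $|B_k|\le2|Z|/k$. Let $\deg b$ denote the degree of $b$ in $M$. Since $M$ contains no $K_{t,t}$, we have $\sum_{b\in B_k}\binom{\deg b}{t}=O_t(mk^{t-1})$. By H\"older's inequality,
$$\sum_{b\in B_k}\deg b\le t|B_k|+O_t\bigl(m^{1/t}(k|B_k|)^{1-1/t}\bigr)\le t|B_k|+O_t\bigl(m^{1/t}|Z|^{1-1/t}\bigr).$$
Sum over $k=2,4,8,\dots$ up to $2m$. The points of depth at most $1$ contribute at most $|B|$.\qed

\medskip
\noindent{\it Proof of Lemma~\ref{lem:hit}. }
Mark each vertex independently with probability $1/(4d)$, and let $I$ consist of the marked vertices with no marked neighbor. This set is independent. Fix one of the given sets, and reveal the marks in rounds. A {\em candidate} is an unrevealed vertex of this set with no neighbor known to be marked.

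In a round, reveal up to $4d$ candidates, stopping at the first marked one, $u$. If there is one, reveal its unrevealed neighbors, stopping at the first marked one, $v$. The round succeeds if $u$ exists and $v$ does not, and then $u\in I$. Given the earlier rounds, this has probability at least $(1-e^{-1})\cdot\frac34>\frac13$.

A failed round removes at most $6d$ candidates: up to $4d$ in the search for $u$, and the neighbors of $u$ and $v$. So $\lceil2\log n\rceil$ rounds can be played, and all of them fail with probability at most $(2/3)^{2\log n}<1/n$. With positive probability, $I$ meets every given set.\qed

\end{document}
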